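\documentclass{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{quest}[thm]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\CP}{\mathbb{CP}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\aut}{aut}

\begin{document}

\title[Almost nonnegative curvature and rational homotopy type]
{Almost nonnegative curvature, rational homotopy type, and rigidity of the signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that almost nonnegative curvature restricts the rational homotopy type of a manifold even among nilpotent, rationally elliptic spaces. In particular, there is a closed manifold with free abelian fundamental group and with universal cover homotopy equivalent to $\Sp^2\times\Sp^2$, no finite cover of which is homotopy equivalent to an almost nonnegatively curved manifold. Nevertheless, its product with three suitable spheres is almost nonnegatively curved. The same example answers a question of Kapovitch, Petrunin and Tuschmann on fibering over nilmanifolds.
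\end{abstract}

\maketitle

\section{Introduction}

A basic problem about almost nonnegatively curved manifolds is to decide which homotopy types they can have. Kapovitch, Petrunin and Tuschmann \cite{KPT} proved that they have finite covers which are nilpotent spaces, and it is conjectured that they are rationally elliptic. In this article we find a restriction of a different kind. It is a polynomial relation in the rational cohomology ring, and it fails for many nilpotent, rationally elliptic manifolds with small Betti numbers.

\begin{defn}
A closed smooth manifold $M$ is \emph{almost nonnegatively curved} if for every $\varepsilon>0$ it has a Riemannian metric with $\sec\cdot\diam^2\ge-\varepsilon$.
\end{defn}

This property passes to finite covers. By a theorem of Fukaya and Yamaguchi \cite{FY}, it also passes from the base of a bundle to its total space, provided that the fiber is closed and nonnegatively curved and the structure group acts on it by isometries.

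Manifolds and fiber bundles will be smooth. Cohomology has rational coefficients unless others are shown, and $T=T^k$ is the $k$-dimensional torus.

\subsection{}
We begin with the earlier work that is closest to ours. Let $M$ be almost nonnegatively curved.
\begin{enumerate}[$\diamond$]
\item The Betti numbers of $M$ are bounded in terms of its dimension \cite{G}.
\item A finite cover of $M$ is a fiber bundle over a torus of dimension $b_1(M)$ \cite{Yam}.
\item The group $\pi_1M$ has a nilpotent subgroup of finite index \cite{FY}, and the index can be bounded in terms of the dimension \cite{KPT}.
\item A finite cover of $M$ is a nilpotent space and is a bundle over a nilmanifold with simply connected fiber \cite{KPT}.
\item The rational homotopy theory of such bundles is studied in \cite{BLO}. Further restrictions on $\pi_1M$ are known when $M$ carries a topological torus action \cite{Wi}.
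\end{enumerate}
The two fibration theorems do not obviously say anything about homotopy type beyond the fundamental group, because every map is homotopy equivalent to a fibration. We will see that they do.

\subsection{}
Fix integers $d_1\ge\dots\ge d_r\ge2$ and put
\[
F=\CP^{d_1-1}\times\dots\times\CP^{d_r-1},\qquad
m=\sum_j(d_j-1),\qquad \chi=\prod_jd_j .
\]
Thus $F$ has real dimension $2m$ and Euler characteristic $\chi$.

\begin{defn}
A \emph{twisting} over a connected space $B$ is a collection $a$ of classes
\[
a_{j,\alpha}\in H^{2(d_j-|\alpha|)}(B),\qquad
1\le j\le r,\quad \alpha\in\Z_{\ge0}^r,\quad |\alpha|<d_j .
\]
With variables $x_1,\dots,x_r$ of degree $2$, we set
\begin{equation}\label{e:f}
f_j=x_j^{d_j}-\sum_{|\alpha|<d_j}a_{j,\alpha}\,x^\alpha,
\qquad
A(a)=H^*(B)[x_1,\dots,x_r]/(f_1,\dots,f_r).
\end{equation}
\end{defn}

The total space of any fibration over $B$ with fiber $F$ and trivial monodromy has a cohomology ring of this form. Indeed, in the Serre spectral sequence the relation $x_j^{d_j}=0$ and the Leibniz rule force $x_j$ to survive.

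\begin{main}[Obstruction Theorem]\label{A}
Assume $r\ge2$. There is a nonzero rational polynomial $P$ in the variables $a_{j,\alpha}$, depending only on $d_1,\dots,d_r$, with the following property. Let $a$ be a twisting over a torus of any dimension. If $A(a)$ is the cohomology ring of an almost nonnegatively curved manifold which is a nilpotent space, then $P(a)=0$.
\end{main}

The assumption $r\ge2$ is necessary: for $r=1$ every twisting occurs (Remark~\ref{r:one}).

\begin{ex}
Let $F=\Sp^2\times\Sp^2$. After completing squares, the rings in question are
\[
H^*(T)[x,y]/(x^2-uy-b,\ y^2-vx-c),\qquad u,v\in H^2(T),\quad b,c\in H^4(T).
\]
If $u=0$ or $v=0$, then Lemma~\ref{l:lift} realizes this ring by an iterated linear $\Sp^2$-bundle over $T$, which is almost nonnegatively curved. So either sphere can be twisted over the other at will. Theorem~\ref{A} says that the two twists cannot be made at once in a generic way.
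\end{ex}

\subsection{}
The relation in Theorem~\ref{A} does not hold for closed manifolds in general.

\begin{main}[Nonexistence Theorem]\label{B}
Assume $r\ge2$. For every sufficiently large $k$ there is a closed manifold $M$ with a map $M\to T^k$ such that:
\begin{enumerate}[(i)]
\item the homotopy fiber of the map is $F$, and $\pi_1M=\Z^k$ acts trivially on all homotopy groups of $M$;
\item no almost nonnegatively curved nilpotent manifold has the rational cohomology ring of $M$;
\item no finite cover of $M$ is homotopy equivalent to an almost nonnegatively curved manifold, or to a closed manifold which is a fiber bundle over $T^k$.
\end{enumerate}
\end{main}

By (i), the manifold $M$ is nilpotent and rationally elliptic, and its total Betti number over any field is smaller than that of the torus of the same dimension.

It is asked in \cite[Section 6.3]{KPT} whether a map from a closed manifold to a nilmanifold, with a simply connected closed manifold as homotopy fiber, can be deformed to a bundle projection on some finite cover. Theorem~\ref{B} shows that the answer is negative, even if the manifold may be replaced by any other one of the same homotopy type. This distinguishes our obstruction from those which use a large Pontryagin class of one particular manifold, as in \cite{ERW}.

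\subsection{}
The obstruction disappears after multiplication by spheres.

\begin{main}[Stabilization Theorem]\label{C}
The manifold $M$ in Theorem~\ref{B} can be chosen so that, for some $n_0,\dots,n_r\ge2$, the product
\[
M\times\Sp^{n_0}\times\dots\times\Sp^{n_r}
\]
is almost nonnegatively curved.
\end{main}

Hence almost nonnegative curvature does not pass from a product to its factors, even up to finite covers and homotopy equivalence. No obstruction which is inherited by factors can prove Theorem~\ref{B}.

\subsection{}
These results have definite limits. They concern infinite fundamental groups and give no obstruction for simply connected manifolds. They do not settle the conjectures on $\pi_1$, on $\pi_2$, or on ellipticity in \cite[Section~6]{KPT}. The polynomial $P$ and the bound on $k$ are not explicit.

Curvature enters Theorem~\ref{A} only through Yamaguchi's fibration theorem. We combine it with the family signature theorem and a trace formula for the vertical Euler class. These two tools were used together by Randal-Williams \cite{RW} to study tautological rings. The new step is to show that the resulting equations have no solution for a generic twisting, whatever the Pontryagin classes may be. A solution would look like the fixed point data of a torus action, as in the rigidity of the signature \cite{AH}, and such data depend on too few parameters.

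Section~\ref{s:covers} explains how finite covers of the torus remove torsion obstructions. Section~\ref{s:rigid} constructs $P$. Theorems \ref{A}, \ref{B} and \ref{C} are proved in Sections \ref{s:A}, \ref{s:B} and \ref{s:C}, and Section~\ref{s:open} lists some questions.

\section{Fibrations over tori and finite covers}\label{s:covers}

The method of this section is standard; compare \cite{BK} and \cite[15A]{Wa}.

Let $E\to T$ be a fibration which is fiber homotopically trivial over the $1$-skeleton. Assume that the fiber $\Phi$ over the origin has the homotopy type of a connected finite complex; it may be a point. Let $[d]\colon T\to T$ be multiplication by $d\ge1$, and let $E_d=[d]^*E$. The finite covering $E_d\to E$ is a map of pairs $(E_d,\Phi)\to(E,\Phi)$. These pairs are homotopy equivalent to finite pairs of dimension bounded independently of $d$.

The words \emph{after a cover} will mean that we replace $E$ by some $E_d$ and pull back all maps, bundles and classes chosen so far.

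\begin{lem}\label{l:kill}
Let $G$ be a torsion abelian group. Every class in $H^*(E,\Phi;G)$ vanishes after a cover. So does every torsion class in $H^*(E,\Phi;\Z)$.
\end{lem}

\begin{proof}
The Serre spectral sequences of $(E,\Phi)$ and $(E_d,\Phi)$ have the same second page
\[
H^p(T,\mathrm{pt};H^q(\Phi;G)).
\]
These groups are torsion and vanish for $p=0$. The covering acts on them as multiplication by $d^p$. For a suitable $d$, a given class of filtration $p$ therefore pulls back to a class of filtration $p+1$. After at most $k$ such steps it vanishes. The last statement follows because an integral torsion class is the Bockstein of a class with finite coefficients.
\end{proof}

\begin{lem}\label{l:lift}
Let $Y\to Y_\Q$ be the rationalization of a simply connected space. Suppose that a map $E\to Y_\Q$ is given, together with a lift to $Y$ of its restriction to $\Phi$. After a cover, this lift extends to $E$.
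\end{lem}

\begin{proof}
The homotopy fiber of $Y\to Y_\Q$ has torsion homotopy groups. Lift through the Moore--Postnikov tower, removing the obstruction at each stage by Lemma~\ref{l:kill}. The dimension is bounded, so there are finitely many stages.
\end{proof}

For example, a complex vector bundle over $\Phi$ extends to $E$ after a cover, and its rational Chern classes may be any prescribed extensions of those on $\Phi$.

Since $[d]^*$ is an automorphism of $H^*(T)$, the rings $A([d]^*a)$ and $A(a)$ are isomorphic.

\begin{rmk}\label{r:one}
Let $r=1$. After a cover, $T$ carries a complex vector bundle of rank $d_1$ with any prescribed rational Chern classes. The projectivizations of these bundles are almost nonnegatively curved nilpotent manifolds, and they realize all the rings $A(a)$.
\end{rmk}

\section{Rigidity of the signature}\label{s:rigid}

In this section $r\ge2$. We prove the following statement, in which curvature plays no role.

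\begin{thm}\label{t:bundle}
There is a nonzero rational polynomial $P$, depending only on $d_1,\dots,d_r$, such that the following holds. Let $\pi\colon E\to B$ be a fiber bundle of closed connected manifolds with simply connected fiber $\Phi$. Assume that $H^*(E)\cong A(a)$ as a graded $H^*(B)$-algebra, and that restriction to the fiber induces an isomorphism $H^*(E)\otimes_{H^*(B)}\Q\cong H^*(\Phi)$. Then $P(a)=0$ in $H^*(B)$.
\end{thm}

\subsection{The universal algebra}
Regard the $a_{j,\alpha}$ as indeterminates. Define $f_j$ by \eqref{e:f} and put
\[
S=\Q[a_{j,\alpha}],\qquad \mathcal A=S[x_1,\dots,x_r]/(f_1,\dots,f_r).
\]
The leading terms $x_j^{d_j}$ are pairwise coprime. Hence $\mathcal A$ is a free $S$-module with basis $x^\beta$, $0\le\beta_j<d_j$, and reduction to this basis does not raise the degree in $x$. Only one basis element has degree $m$ in $x$, namely
\[
x^{\mathrm{top}}=x_1^{d_1-1}\cdots x_r^{d_r-1}.
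\]
Let $\int\colon\mathcal A\to S$ be the coefficient of $x^{\mathrm{top}}$, and let
\[
e=\det\left(\partial f_j/\partial x_i\right)\in\mathcal A .
\]
Since $e-\chi\cdot x^{\mathrm{top}}$ has degree less than $m$, we have $\int e=\chi$.

Give the $a_{j,\alpha}$ complex values, and let $Z\subset\C^r$ be the set of common zeros of the $f_j$. For $f_j=x_j^{d_j}-1$ this set consists of $\chi$ simple zeros, so the same is true on a Zariski open set of parameters. There we have
\begin{equation}\label{e:loc}
\int g=\sum_{z\in Z}\frac{g(z)}{e(z)} .
\end{equation}
Indeed, the Euler--Jacobi formula \cite[Chapter 5]{GH} says that the right side vanishes if $\deg g<m$. So the right side is a multiple of $\int g$, and taking $g=e$ shows that the factor is $1$. It follows from \eqref{e:loc} that
\begin{equation}\label{e:tr}
\int e\cdot g=\tr(g)
\end{equation}
identically over $S$, where $\tr(g)$ is the trace of multiplication by $g$ on $\mathcal A$.

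\subsection{Preliminary lemmas}
We say that complex values of the $a_{j,\alpha}$ are \emph{generic} if they are algebraically independent over $\Q$.

\begin{lem}\label{l:subsum}
For generic parameters, the only nonempty subset $Z'\subset Z$ with $\sum_{z\in Z'}1/e(z)=0$ is $Z$ itself.
\end{lem}

\begin{proof}
Consider the variety of triples $(a,z,z')$, where $z\ne z'$ are common zeros of the $f_j$. The constant and linear coefficients of each $f_j$ are among the parameters. Therefore this variety is a bundle of affine spaces over $\{z\ne z'\}\subset\C^r\times\C^r$, and so it is irreducible. It follows that the Galois group of the points of $Z$ over $\Q(a)$ acts doubly transitively on $Z$. Consequently, its representation on $\Q^Z$ modulo the constant vectors is irreducible.

The vectors $c\in\Q^Z$ with $\sum_z c_z/e(z)=0$ form a proper invariant subspace. This subspace contains the constant vectors, by \eqref{e:loc} with $g=1$. Hence it contains nothing else.
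\end{proof}

The next lemma is the only place where $r\ge2$ is needed.

\begin{lem}\label{l:trdeg}
For generic parameters, the numbers $e(z)$, $z\in Z$, generate a field of transcendence degree at least $m+1$ over $\Q$.
\end{lem}

\begin{proof}
The $e(z)$ are algebraic functions of $a$. It suffices to show that their logarithmic differentials have rank at least $m+1$ at one point. We use the point $f_j=x_j^{d_j}-1$, where $Z$ is a product of groups of roots of unity.

Replace one equation by $x_j^{d_j}-1-\varepsilon x^\alpha$. Only the coordinate $z_j$ of a zero moves, and the derivative of $\log z_j$ at $\varepsilon=0$ is $z^\alpha/d_j$. The Jacobian determinant becomes
\[
e(z)=\left(d_jz_j^{d_j-1}-\varepsilon\,\alpha_j\,z^\alpha/z_j\right)\prod_{i\ne j}d_iz_i^{d_i-1}.
\]
Hence
\[
\frac{d}{d\varepsilon}\Big|_{\varepsilon=0}\log e(z)=\frac{d_j-1-\alpha_j}{d_j}\cdot z^\alpha .
\]
Thus the image of the differential in $\C^Z$ contains the character $z^\alpha$ whenever there is an index $j$ with $|\alpha|<d_j$ and $\alpha_j\ne d_j-1$.

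Taking $j=1$, we obtain the $m$ characters
\[
z_1^s\quad(0\le s\le d_1-2),\qquad z_i^s\quad(i\ge2,\ 1\le s\le d_i-1).
\]
If $d_1\ge3$, we also obtain $z_1z_2$, again with $j=1$. If $d_1=2$, we also obtain $z_1$, with $j=2$. In both cases we have $m+1$ distinct characters of $Z$, and distinct characters are linearly independent.
\end{proof}

The last step of the following proof is a simple case of the decomposition of sums of reciprocals of linear forms in \cite{Te}.

\begin{lem}\label{l:coth}
Let $Z$ be a nonempty finite set, and let $w_{z,i}$, for $z\in Z$ and $1\le i\le m$, be nonzero complex numbers. Suppose that the meromorphic function
\[
t\mapsto\sum_{z\in Z}\prod_{i=1}^m\coth(t\,w_{z,i})
\]
is constant. Then there is a nonempty subset $Z'\subset Z$ such that
\begin{enumerate}[(i)]
\item $\sum_{z\in Z'}\prod_iw_{z,i}^{-1}=0$;
\item the numbers $w_{z,i}$ with $z\in Z'$ span a $\Q$-vector space of dimension at most $m$.
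\end{enumerate}
\end{lem}

\begin{proof}
Choose a basis $\omega=(\omega_1,\dots,\omega_\rho)$ of the additive group generated by all the $w_{z,i}$. Then $w_{z,i}=\ell_{z,i}(\omega)$ for nonzero integral linear forms $\ell_{z,i}$.

Each factor $\coth(t\,w_{z,i})$ is a rational function of $\exp(2t\omega_1),\dots,\exp(2t\omega_\rho)$. These exponentials are algebraically independent over $\C$, since the $\omega_s$ are linearly independent over $\Q$. So the assumed identity remains valid, with the same constant, when $\omega$ is replaced by a variable $u\in\C^\rho$. Its leading term at $t=0$ gives
\begin{equation}\label{e:formal}
\sum_{z\in Z}\prod_{i=1}^m\frac1{\ell_{z,i}(u)}=0 .
\end{equation}

Let $V_z$ be the $\Q$-span of $\ell_{z,1},\dots,\ell_{z,m}$. Choose one of these spaces, $V$, which is minimal under inclusion, and put $Z'=\{z: V_z=V\}$. Then (ii) holds.

Choose $v\in\Q^\rho$ which is annihilated by $V$ and by none of the forms $\ell_{z,i}\notin V$. In \eqref{e:formal} replace $u$ by $u+sv$ and let $s\to\infty$. The terms with $z\in Z'$ do not change. By minimality, every other term contains a form outside $V$, so it tends to zero. Hence the sum over $Z'$ vanishes identically. Setting $u=\omega$ gives (i).
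\end{proof}

\subsection{The polynomial $P$}
Let $R$ be the ring obtained from $S$ by adjoining an invertible indeterminate $\lambda$ and indeterminates $y_{i,\beta}$, where $1\le i<m$ and $x^\beta$ runs over the basis of $\mathcal A$. In $\mathcal A\otimes_SR$ set
\[
p_i=\sum_\beta y_{i,\beta}\,x^\beta\quad(i<m),\qquad p_m=\lambda^2e^2,\qquad p_i=0\quad(i>m).
\]
Let $L_0=1,L_1,L_2,\dots$ be the Hirzebruch polynomials. Define $J\subset R$ to be the ideal generated by the elements
\[
\int L_j(p_1,p_2,\dots),\qquad j\ge0,\quad 2j\ne m .
\]

\begin{prop}\label{p:ideal}
The intersection $J\cap S$ is not zero.
\end{prop}

\begin{proof}
Suppose that $J\cap S=0$. Then $J$ is contained in a prime ideal of $R$ which meets $S$ only in zero. The residue field of this ideal is finitely generated over $\Q$, so it embeds in $\C$. We obtain complex values of all the indeterminates such that $J$ vanishes, $\lambda\ne0$, and the $a_{j,\alpha}$ are generic.

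For each $z\in Z$, choose $w_{z,1},\dots,w_{z,m}\in\C$ so that $p_i(z)$ is the $i$-th elementary symmetric function of their squares. Since $p_m(z)=\lambda^2e(z)^2\ne0$, these numbers are nonzero, and their signs can be chosen so that
\begin{equation}\label{e:prod}
\prod_iw_{z,i}=\lambda\cdot e(z).
\end{equation}
By \eqref{e:loc} and the definition of the $L_j$,
\[
\sum_{j\ge0}t^{2j}\int L_j
=\sum_{z\in Z}\frac1{e(z)}\prod_i\frac{t\,w_{z,i}}{\tanh(t\,w_{z,i})}
=\lambda\, t^m\sum_{z\in Z}\prod_i\coth(t\,w_{z,i}).
\]
As $J$ vanishes, the left side is a constant multiple of $t^m$. So Lemma~\ref{l:coth} applies and gives a subset $Z'$. By \eqref{e:prod} and Lemma~\ref{l:subsum}, we have $Z'=Z$.

Thus all the $w_{z,i}$ are rational linear combinations of the same $m$ numbers $\omega_1,\dots,\omega_m$. Choose $\mu$ with $\mu^m=\lambda$. By \eqref{e:prod}, every $e(z)$ lies in the field
\[
\Q(\omega_1/\mu,\dots,\omega_m/\mu).
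\]
This contradicts Lemma~\ref{l:trdeg}.
\end{proof}

From now on, $P$ is a fixed nonzero element of $J\cap S$.

\subsection{Proof of Theorem~\ref{t:bundle}}
The fiber $\Phi$ has dimension $2m$. Its cohomology is restricted from $E$, so $\pi_1B$ acts on it trivially. In particular, the vertical tangent bundle $T_\pi$ can be oriented.

Integration along the fiber, $\pi_!$, is $H^*(B)$-linear and lowers degree by $2m$. It kills every basis element except $x^{\mathrm{top}}$. Hence $\pi_!=\kappa\int$ for some $\kappa\in\Q\setminus\{0\}$.

Let $b_\beta$ be the basis dual to $x^\beta$ for the pairing $(g,h)\mapsto\pi_!(gh)$. This pairing is perfect by Poincar\'e duality on $\Phi$. By the Leray--Hirsch theorem,
\[
H^*(E\times_BE)=H^*(E)\otimes_{H^*(B)}H^*(E),
\]
and the class dual to the diagonal is $\sum x^\beta\otimes b_\beta$. Its restriction to the diagonal is the Euler class $e(T_\pi)$. Therefore $\pi_!(e(T_\pi)\,g)=\tr(g)$ for all $g$. Comparing with \eqref{e:tr}, we get $e(T_\pi)=e/\kappa$.

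Since $T_\pi$ is an oriented vector bundle of rank $2m$,
\[
p_m(T_\pi)=e^2/\kappa^2,\qquad p_i(T_\pi)=0\quad(i>m).
\]
Define a ring homomorphism $R\to H^{\mathrm{even}}(B)$ as follows. Send the indeterminates $a_{j,\alpha}$ to the given twisting, $\lambda$ to $1/\kappa$, and the $y_{i,\beta}$ to the coordinates of $p_i(T_\pi)$. This homomorphism sends $\int L_j$ to $\kappa^{-1}\pi_!L_j(T_\pi)$.

For $2j<m$ this class has negative degree, so it is zero. For $2j>m$ it is zero by the family signature theorem \cite{At}: if $\pi_1B$ acts trivially on the middle real cohomology of the fiber, then all components of $\pi_!L(T_\pi)$ of positive degree vanish. Thus the homomorphism kills $J$, and $P(a)=0$. \qed

\section{Proof of the Obstruction Theorem}\label{s:A}

A finite covering of nilpotent spaces of finite type induces isomorphisms on rationalized homotopy groups, and hence on rational cohomology \cite{HMR}. We use this repeatedly.

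\begin{lem}\label{l:torus}
Let $M$ be a closed manifold which is a nilpotent space, with $\pi_1M=\Z^k$ and $H^*(M)\cong A(a)$ for a twisting $a$ over $T^k$. If $M$ is a fiber bundle over a $k$-dimensional torus $B$, then $P(a)=0$.
\end{lem}

\begin{proof}
Lifting the projection to a finite cover of $B$, we may assume that its fiber $\Phi$ is connected. The map $\pi_1M\to\pi_1B$ is then onto, hence an isomorphism, and $\Phi$ is simply connected.

The subalgebra of $A(a)$ generated in degree one is $H^*(T^k)$. So the given isomorphism identifies $H^*(T^k)$ with $H^*(B)$, and $a$ becomes a twisting over $B$. In particular, $H^*(M)$ is a free $H^*(B)$-module.

Since $M$ is nilpotent, $\pi_1B$ acts nilpotently on $H^*(\Phi)$. The Eilenberg--Moore spectral sequence therefore converges \cite{Dw}. By freeness it reduces to the isomorphism $H^*(M)\otimes_{H^*(B)}\Q\cong H^*(\Phi)$. Now apply Theorem~\ref{t:bundle}.
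\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Let $M$ be almost nonnegatively curved and nilpotent, with $H^*(M)\cong A(a)$ for a twisting over $T^k$. Put $\Gamma=\pi_1M$, and let $\Gamma_i$ be its lower central series.

The kernel of the cup product $\Lambda^2H^1(M)\to H^2(M)$ is dual to $(\Gamma_2/\Gamma_3)\otimes\Q$. In $A(a)$ this kernel is zero. Since $\Gamma$ is finitely generated and nilpotent, $\Gamma_2$ is finite. Hence $\Gamma$ contains $\Z^k$ as a subgroup of finite index.

Passing to a finite cover, we may assume that $\Gamma=\Z^k$. By Yamaguchi's theorem \cite{Yam} (see also \cite[Theorem C]{KPT}), a further finite cover is a fiber bundle over a $k$-dimensional torus. Neither cover changes the cohomology ring, so $P(a)=0$ by Lemma~\ref{l:torus}.
\end{proof}

\section{Proof of the Nonexistence Theorem}\label{s:B}

We first show that closed manifolds realize all twistings.

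\begin{prop}\label{p:real}
Let $a$ be a twisting over $T=T^k$, where $k+2m\ge5$. There is a fibration $\pi\colon E\to T$ with fiber $F$, trivial over the $1$-skeleton, such that $E$ is homotopy equivalent to a closed manifold and $H^*(E)\cong A([d]^*a)$ over $H^*(T)$ for some $d\ge1$.
\end{prop}

\subsection{The fibration}
Consider the Sullivan algebra
\[
H^*(T)\otimes\Lambda(x_1,\dots,x_r,\eta_1,\dots,\eta_r),\qquad Dx_j=0,\quad D\eta_j=f_j .
\]
The $f_j$ form a regular sequence, so its cohomology is $A(a)$. It defines a fibration over $T$ with fiber $F_\Q$ \cite{Su}. All $a_{j,\alpha}$ have degree at least two, so this fibration is trivial over the $1$-skeleton. It is therefore classified by a map $T\to B\aut_1(F_\Q)$, where $\aut_1$ is the monoid of self-maps homotopic to the identity.

Since $F$ is a finite simply connected complex, $B\aut_1(F_\Q)$ is the rationalization of the simply connected space $B\aut_1(F)$ \cite{HMR}. By Lemma~\ref{l:lift}, the classifying map lifts to $B\aut_1(F)$ after a cover. This gives $E$. It is a finite oriented Poincar\'e complex of dimension $n=k+2m$ \cite{Go}.

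\subsection{A normal map}
The restriction $H^*(E)\to H^*(F)$ is onto. Extend the Hirzebruch class $L(TF)$ to a class $\mathcal L'\in H^{4*}(E)$, and put
\[
\mathcal L=\mathcal L'-\pi^*\bigl(\pi_!\mathcal L'-\sign F\bigr)\cdot x^{\mathrm{top}} .
\]
Then $\mathcal L$ still extends $L(TF)$, and $\pi_!\mathcal L$ has no components of positive degree.

The components of the $L$-class are coordinates on $BSO_\Q$. By Lemma~\ref{l:lift}, after a cover there is a stable oriented vector bundle $\tau$ over $E$ which extends $TF$ and has $L(\tau)=\mathcal L$.

The Spivak fibration of $E$ restricts to that of $F$. Its sum with the spherical fibration of $\tau$ is thus a map $E\to BSG$ with a given nullhomotopy on $F$. The homotopy groups of $BSG$ are finite, so by Lemma~\ref{l:kill} the nullhomotopy extends to $E$ after a cover. We obtain a degree one normal map $\varphi\colon N\to E$, with $TN$ stably isomorphic to $\varphi^*\tau$. Its restriction over $F$ is normally bordant to the identity of $F$.

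\subsection{Surgery}
For $I\subset\{1,\dots,k\}$, let $T_I$ be the corresponding coordinate subtorus, and put $E_I=\pi^{-1}(T_I)$. By transversality, $\varphi$ restricts to a normal map over $E_I$. Let $s_I\in L_{2m+|I|}(\Z)$ be its simply connected surgery obstruction.

We use two standard consequences of the splitting theorem \cite{Sh}; see \cite[13A, 13B, 15A]{Wa}. First, the $s_I$ are the coordinates of the surgery obstruction of $\varphi$ in
\[
L_n(\Z[\Z^k])\cong\bigoplus_IL_{2m+|I|}(\Z).
\]
Second, pulling back by $[d]$ multiplies $s_I$ by $d^{|I|}$. The reason is that the $I$-th summand consists of products of simply connected surgery problems with the complementary subtorus, and the preimage of that subtorus has $d^{|I|}$ components.

We have $s_\varnothing=0$. If $I\ne\varnothing$ and $\dim E_I$ is divisible by four, then
\[
8s_I=\langle\mathcal L,[E_I]\rangle-\sign E_I .
\]
The first term equals $\langle\pi_!\mathcal L,[T_I]\rangle=0$. The second term is zero as well: for $0\ne\theta\in H^1(T_I)$, the subspace $\theta\cdot H^*(E_I)$ is graded, isotropic and of half the total dimension.

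The remaining $s_I$ lie in groups of order at most two, so they vanish after pulling back by $[2]$. Surgery then turns $\varphi$ into a homotopy equivalence. This proves Proposition~\ref{p:real}. \qed

\subsection{Proof of Theorem~\ref{B}}
Let $q$ be the total degree of $P$. For large $k$ we can choose each $a_{j,\alpha}\in H^*(T^k)$ to be a sum of $q$ monomials in the standard generators of $H^1(T^k)$, with no generator used twice in the whole collection. The monomials in the $a_{j,\alpha}$ with all exponents at most $q$ are then linearly independent. Hence $P(a)\ne0$.

Let $M\simeq E$ be given by Proposition~\ref{p:real}, so that $H^*(M)\cong A(a)$. Property (i) holds because $F$ is simply connected and the fibration is trivial over the $1$-skeleton. Property (ii) follows from Theorem~\ref{A}.

Finally, any closed manifold homotopy equivalent to a finite cover of $M$ is nilpotent, has fundamental group $\Z^k$, and has cohomology ring $A(a)$. So (iii) follows from Theorem~\ref{A} and Lemma~\ref{l:torus}. \qed

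\section{Proof of the Stabilization Theorem}\label{s:C}

We keep the notation $M\simeq E$, and write $H^*(E)=A(a)$ over $H^*(T)$. The conclusions of Theorem~\ref{B} persist after a cover, so we may continue to take covers.

The idea is to exchange the two factors in $(\Sp^{2d-1}\times\Sp^{2N-1})/\Sp^1$. This manifold is a sphere bundle both over $\CP^{d-1}$ and over $\CP^{N-1}$.

\subsection{Sphere bundles over $E$}
By Lemma~\ref{l:lift}, after a cover there are line bundles $\xi_j$ over $E$ which extend the hyperplane bundles of the factors of $F$ and have rational Chern classes $x_j$.

Stable spherical fibrations over a finite complex form a finite group. Hence we can choose $N>d_1$ such that the sphere bundle of each $\xi_j^{\oplus N}$ is fiber homotopically trivial. Let $E'\to E$ be the fiber product of these $r$ sphere bundles. Then
\[
E'\simeq M':=M\times(\Sp^{2N-1})^r .
\]
The fibration $E'\to T$ satisfies the assumptions of Section~\ref{s:covers}. Its fiber is
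\[
F'=\prod_j(\Sp^{2d_j-1}\times\Sp^{2N-1})/\Sp^1,
\]
where each circle acts diagonally.

Over $E'$, the bundle $\xi_j$ has $N$ tautological sections without common zeros. They define a map over $T$,
\[
\psi\colon E'\to Y:=T\times(\CP^{N-1})^r,
\]
which pulls back the $j$-th hyperplane class $h_j$ to $x_j$.

\subsection{Sphere bundles over $Y$}
Apply Lemma~\ref{l:lift} to the trivial fibration $Y\to T$. After a cover, there are complex vector bundles $V_j$ of rank $d_j$ over $Y$ such that:
\begin{enumerate}[(i)]
\item on $(\CP^{N-1})^r$, the bundle $V_j$ is the sum of $d_j$ copies of the $j$-th hyperplane bundle;
\item the rational Euler class of $V_j$ is $f_j(h_1,\dots,h_r)$.
\end{enumerate}
Let $W\to Y$ be the fiber product of the sphere bundles of the $V_j$. Since $Y$ is nonnegatively curved, $W$ is almost nonnegatively curved by \cite{FY}.

By (i), the fiber of $W\to T$ is again $F'$. This identification is a lift of $\psi|_{F'}$ to $W$. In other words, it is a section over $F'$ of the sphere bundle of each $\psi^*V_j$. We extend these sections to $E'$.

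The first obstruction lies in $H^{2d_j}(E',F';\Z)$. Its image in $H^{2d_j}(E')$ is $f_j(x_1,\dots,x_r)=0$. Since $N>d_j$, we have $H^{2d_j-1}(F')=0$, so the obstruction is a torsion class. The higher obstructions have finite coefficients, because the sphere has odd dimension. By Lemma~\ref{l:kill}, the sections extend after a cover.

We obtain a map $E'\to W$ over $T$ which is a homotopy equivalence on fibers. Hence $M'\simeq W$.

\subsection{Final step}
We finish with the argument of Mazur \cite{Ma}. For large $n_0$, a homotopy equivalence $W\to M'$ is homotopic to an embedding of $W$ in the interior of $M'\times D^{n_0+1}$. The complement of an open tubular neighborhood of $W$ is an $h$-cobordism. The Whitehead group of $\Z^k$ is trivial \cite{BHS}, so this cobordism is a product.

Thus $M'\times\Sp^{n_0}$ is diffeomorphic to the sphere bundle of a vector bundle over $W$. By \cite{FY} it is almost nonnegatively curved. This proves Theorem~\ref{C}, with $n_1=\dots=n_r=2N-1$. \qed

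\section{Open questions}\label{s:open}

\subsection{Small examples}
The polynomial $P$ was obtained by elimination, and we have no bound on its degree.

\begin{quest}
What is the smallest $k$ for which Theorem~\ref{B} holds with $F=\Sp^2\times\Sp^2$?
\end{quest}

\subsection{The simply connected case}
The rings $A(a)$ also make sense for twistings over products of complex projective spaces. They are then the cohomology rings of simply connected, rationally elliptic spaces. Theorem~\ref{t:bundle} still applies to them, but we know no reason why a metric of almost nonnegative curvature should produce a bundle over this base.

\begin{quest}
Is one of these rings not the rational cohomology ring of any simply connected, almost nonnegatively curved manifold?
\end{quest}

\subsection{Stable obstructions}
In view of Theorem~\ref{C}, the classification may be simpler after stabilization.

\begin{quest}
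Which nilpotent, rationally elliptic closed manifolds become almost nonnegatively curved after passing to a finite cover and multiplying by spheres?
\end{quest}

\end{document}
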